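\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Stein complements in tamed almost complex $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the complement of a hyperplane section of a closed symplectic $4$-manifold is Stein for the ambient almost complex structure. If $c_1\cdot[\omega]>0$, the complement has a strictly plurisubharmonic exhaustion for every tamed $J$ which makes the section holomorphic. If $c_1\cdot[\omega]\le 0$, every such $J$ has $C^0$-small perturbations for which the complement contains a compact Levi-flat hypersurface. The main step is an intersection theorem: a compact local maximum set without closed curves meets every $J$-holomorphic curve of positive Chern number, apart from exceptional spheres. It is proved by deforming curves of least area, using a continuity principle which allows singular limits.
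\end{abstract}

\maketitle

\section{Introduction}
The complement of a hyperplane section of a projective manifold is Stein. Indeed, if $s$ is the defining section, then $-\log|s|$ is a strictly plurisubharmonic exhaustion. This function underlies the Morse theoretic proof of the Lefschetz theorem, and it has a symplectic counterpart. Donaldson \cite{Do} constructed symplectic hyperplane sections of every large degree, and Giroux \cite{Gi} showed that they can be chosen with Stein complement. However, Giroux's complex structure depends on the section and in general does not extend across it. In this paper the almost complex structure is given on the closed manifold.

Let $(M,\omega)$ be a closed connected symplectic $4$-manifold. Following \cite{Gi}, a {\it hyperplane section} is any closed embedded symplectic surface Poincar\'e dual to a positive multiple of $[\omega]$. It need not come from Donaldson's construction. An almost complex structure $J$ is {\it tamed} by $\omega$ if $\omega(\xi,J\xi)>0$ for $\xi\ne0$. As in \cite{EG, DS}, an almost complex manifold is called {\it Stein} if it has a smooth strictly plurisubharmonic exhaustion.

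\begin{question}\label{q}
Let $C\subset M$ be a hyperplane section which is holomorphic for a tamed $J$. Is $(M\setminus C,J)$ Stein?
\end{question}

The classical argument does not survive the loss of integrability. There is no holomorphic defining section, and Rosay \cite{Ro} showed that, even locally, a $J$-holomorphic curve is in general not the logarithmic pole of a plurisubharmonic function. Diederich and Sukhov \cite{DS} solved the Levi problem for smoothly bounded domains in an almost complex manifold that already carries a strictly plurisubharmonic function. In Question \ref{q}, the existence of such a function is the main difficulty. The answer turns out to depend only on a sign.

\begin{theorem}\label{main}
Let $C$ be a hyperplane section of a closed symplectic $4$-manifold $(M,\omega)$, and let $J$ be a tamed almost complex structure for which $C$ is holomorphic.
\begin{enumerate}
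\item If $c_1\cdot[\omega]>0$, then $(M\setminus C,J)$ is Stein.
\item If $c_1\cdot[\omega]\le0$, there are tamed structures $J'$, equal to $J$ near $C$ and arbitrarily $C^0$-close to $J$, for which $M\setminus C$ contains a compact Levi-flat hypersurface. In particular, $(M\setminus C,J')$ has no strictly plurisubharmonic function.
\end{enumerate}
\end{theorem}

No genericity is assumed in the first part. In the second part the failure can be made stable under $C^1$-small perturbations, see Remark \ref{robust}. For a smooth ample divisor $H$ on a projective surface, the theorem says that the complement stays Stein under all tamed deformations which keep $H$ holomorphic exactly when $K\cdot H<0$. The same sign appears in the work of Beiner \cite{Be}, who finds Liouville subdomains with infinite ECH capacities when $[\omega]$ is rational and $c_1\cdot[\omega]\le0$.

The obstruction to the existence of a strictly plurisubharmonic function is a {\it local maximum set}, {\it i.e.} a compact set on which no such function has a local maximum. In the integrable case this notion was studied by S{\l}odkowski \cite{Sl}. Closed curves, compact Levi-flat hypersurfaces and compact laminations by curves are examples. A local maximum set need not carry a homology class, so intersection numbers cannot be used to make it meet a curve. We show that positivity of the Chern number is a substitute.

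\begin{theorem}\label{meet}
Let $(M,J)$ be a closed connected tamed almost complex $4$-manifold, and let $K\subset M$ be a nonempty local maximum set which contains no closed $J$-holomorphic curve. If an irreducible $J$-holomorphic curve $C$ with $c_1(C)>0$ is disjoint from $K$, then $C$ is an exceptional sphere.
\end{theorem}

Here $C$ may have any genus and any singularities, and an exceptional sphere is an embedded sphere of square $-1$. The scheme of the proof goes back to McDuff's theorem on semi-fillings of $S^3$ \cite{Mc3}: the curves are able to move everywhere, yet they cannot cross a convex barrier. Both halves need new arguments in our setting.

First, $K$ has no regularity. We prove an almost complex form of Oka's lemma, which shows that a limit of curves avoiding $K$ still avoids $K$. The use of a continuity principle with singular limits follows Ivashkovich and Shevchishin \cite{IS}, who applied it to meromorphic hulls.

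Second, curves of positive genus acquire cusps as they move, and automatic transversality then fails. To get past the cusps we adapt Shevchishin's saddle point property \cite{Sh} to the evaluation map, and we give a direct proof of the form we need. Curves with $c_1=1$ are handled by passing to unbranched double covers, which are generically regular by a theorem of Wendl \cite{W3}.

Giroux observed that the complement of any hyperplane section is the interior of a Liouville domain, and that by an example of Auroux in $T^4$ this domain need not be Weinstein \cite[Propositions 5 and 9]{Gi}. Theorem \ref{main} has the following consequence.

\begin{cor}\label{wein}
If $c_1\cdot[\omega]>0$, the Liouville domain complementary to any hyperplane section is Liouville homotopic to a Weinstein domain.
\end{cor}

\section{Local maximum sets}
In this section we reduce the Stein property to statements about local maximum sets, and then prove the continuity principle. Tameness is not used. All almost complex structures are smooth. A {\it closed curve} is a finite union of images of nonconstant holomorphic maps from closed connected Riemann surfaces.

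\subsection{Plurisubharmonic functions}
The Levi form of a function $f$ is $Lf(\xi)=-d(df\circ J)(\xi,J\xi)$, and $f$ is strictly plurisubharmonic if $Lf(\xi)>0$ for all $\xi\ne0$. We use the following standard facts, see \cite[Sections 2 and 3]{DS}. Every tangent vector $\xi$ is the velocity $\gamma_x(0)$ of a holomorphic disc $\gamma$, and then
$$Lf(\xi)=\Delta(f\circ\gamma)(0).$$
In suitable coordinates, $|x-p|^2$ is strictly plurisubharmonic near $p$. Writing $|\partial f(\xi)|^2=df(\xi)^2+df(J\xi)^2$, we have
\begin{equation}\label{chain}
L(\chi\circ f)=\chi'(f)\,Lf+\chi''(f)\,|\partial f|^2.
\end{equation}

\begin{definition}
A compact set $K$ has the {\it local maximum property} at $p\in K$ if there is no strictly plurisubharmonic function $f$ near $p$ such that $f|_K$ has a local maximum at $p$. It has the property {\it off} a closed set $A$ if this holds at all points of $K\setminus A$. It is a {\it local maximum set} if this holds at all of its points.
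\end{definition}

Subtracting $\epsilon|x-p|^2$, we may always assume that the maximum in the definition is strict. It follows that if compact sets $K_i$ have the property off $A$, then so does the closure of their union, provided it is compact. Indeed, a strict local maximum on the closure produces a nearby local maximum on some $K_i$.

We will test the property with functions that are not plurisubharmonic.

\begin{lemma}\label{test}
Suppose the dimension is $4$ and $K$ has the local maximum property at $p$. If $f|_K$ has a local maximum at $p$ and $df(p)\ne0$, then $Lf(\xi)\le0$ whenever $df(\xi)=df(J\xi)=0$.
\end{lemma}
\begin{proof}
These vectors form one complex line. If $Lf$ is positive on it, then by \eqref{chain} the function $e^{Bf}$ is strictly plurisubharmonic near $p$ for large $B$.
\end{proof}

\subsection{A Stein criterion}
The next lemma is a duality argument in the manner of Sullivan \cite{Su} and Harvey--Lawson \cite{HL}.

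\begin{lemma}\label{HB}
Let $B$ be a compact subset of an almost complex manifold which contains no nonempty local maximum set. Then there is a strictly plurisubharmonic function $f$ near $B$.

Suppose moreover that $A\subset B$ is compact, and that $A$ contains every compact subset of $B$ having the local maximum property off $A$. Given $x\in B\setminus A$, we can choose $f$ negative on $A$ and positive at $x$.
\end{lemma}
\begin{proof}
We prove the second statement. The first is obtained by dropping $A$ and $x$ from the argument. Let $SB$ be the set of unit tangent vectors over $B$. If no $f$ exists, the linear space of triples $(Lf|_{SB},-f|_A,f(x))$ misses the open cone of strictly positive triples. By the Hahn--Banach theorem there are nonnegative measures $\mu$ on $SB$ and $\nu$ on $A$, and a number $c\ge0$, not all zero, such that
\begin{equation}\label{dual}
\int Lf\,d\mu-\int f\,d\nu+cf(x)=0\quad\hbox{for all smooth }f.
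\end{equation}
Let $K\subset B$ be the projection of the support of $\mu$.

We claim that $K$ has the local maximum property off $A$. Otherwise there is a strictly plurisubharmonic $f$ on a small ball $D$, disjoint from $A$ and centered at $p\in K$, such that $f|_{K\cap D}$ has a strict maximum at $p$. Choose $t<f(p)$ with $f<t$ on $K\cap(D\setminus\frac12D)$. Let $\chi\ge0$ be smooth and convex, with $\chi=0$ on $(-\infty,t]$ and $\chi'>0$ on $(t,\infty)$. Multiply $\chi(f)$ by a cutoff function supported in $D$ and equal to $1$ near $\frac12D$. The result $\phi$ is nonnegative and vanishes on $A$. Its Levi form is nonnegative over $K$ and positive at $p$. This contradicts \eqref{dual}.

Hence $K\subset A$. Applying \eqref{dual} to a bump function at $x$ gives $c=0$, and then $f=1$ gives $\nu=0$. So $\mu\ne0$ and $\int Lf\,d\mu=0$ for all $f$. The previous paragraph now applies at every point of $K$, so $K$ is a nonempty local maximum set in $B$. This is a contradiction.
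\end{proof}

\begin{prop}\label{crit}
An almost complex manifold $X$ is Stein if it satisfies the following two conditions.
\begin{enumerate}
\item It contains no nonempty local maximum set.
\item For each compact $A\subset X$, the compact sets having the local maximum property off $A$ all lie in one compact subset of $X$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\widehat A$ be the closure of the union of the sets in (2). It is compact, contains $A$, and has the local maximum property off $A$. If $K$ has the property off $\widehat A$, then $K\cup\widehat A$ has it off $A$, so $K\subset\widehat A$. Exhaust $X$ by sets $A_1,A_2,\dots$ of the form $\widehat A$, each in the interior of the next. Put $S_j=A_{j+2}\setminus\operatorname{int}A_{j+1}$.

For $x\in S_j$, Lemma \ref{HB} gives a function $f_x$ which is strictly plurisubharmonic near $A_{j+2}$, negative on $A_j$ and positive at $x$. Let $\chi$ be as in the last proof, with $t=0$. A finite sum of functions $\chi(f_x)$, cut off outside $A_{j+2}$, is a smooth function $g_j\ge0$ on $X$ such that
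$$g_j=0\hbox{ near }A_j,\qquad Lg_j\ge0\hbox{ on }A_{j+2},\qquad g_j>0\hbox{ and }Lg_j>0\hbox{ on }S_j.$$
Take $f_0\in C^\infty(X)$ strictly plurisubharmonic on $A_2$. Choose $c_j>0$ inductively so that $f_0+\sum_{i\le j}c_ig_i$ is strictly plurisubharmonic on $A_{j+2}$ and at least $j$ on $S_j$. The locally finite sum $f_0+\sum c_ig_i$ is the required exhaustion.
\end{proof}

\subsection{The continuity principle}
From now on, $(M,J)$ is a closed almost complex $4$-manifold.

\begin{lemma}\label{germ}
Let $C$ be a closed curve and $K$ a compact set containing no irreducible component of $C$. Then there is a strictly plurisubharmonic function near $C\cap K$.
\end{lemma}
\begin{proof}
By Lemma \ref{HB}, it is enough to show that a local maximum set $Y\subset C\cap K$ is empty. Let $C^\circ$ be the smooth locus of $C$. Its complement in $C$ is finite.

Suppose $Y\cap C^\circ$ is not open in $C^\circ$. Then, in a holomorphic coordinate $z$ on $C^\circ$, some disc $\{|z|<r\}$ misses $Y$ and has a point $p\in Y$ on its boundary. The function $|z|^{-2}$ is strictly subharmonic near $p$, and its restriction to $Y$ has a local maximum at $p$. Extend it to $M$ and add a large multiple of $\operatorname{dist}(\cdot,C)^2$. The Levi form of the added term at $p$ is nonnegative with kernel $T_pC$, so the sum is strictly plurisubharmonic near $p$. This is a contradiction.

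Thus $Y\cap C^\circ$ is a union of connected components of $C^\circ$, and it is empty by the assumption on $K$. So $Y$ is finite. Since an isolated point never has the local maximum property, $Y$ is empty.
\end{proof}

\begin{prop}\label{cont}
Let $C$ be a closed curve. Let $K$ be a compact set which contains no component of $C$ and has the local maximum property at its points in a neighborhood of $C$. If $C$ is a Hausdorff limit of immersed closed curves $C_i$ disjoint from $K$, then $C$ is disjoint from $K$.
\end{prop}
\begin{proof}
Give $M$ a Hermitian metric and embed it isometrically in $\mathbb R^N$. Applying $L$ to the coordinate functions, we get a smooth map $Q:TM\to\mathbb R^N$ such that $\Delta\gamma=Q(\gamma_x)$ for every holomorphic disc $\gamma$. Below, all distances are Euclidean.

Suppose $C\cap K\ne\emptyset$. By Lemma \ref{germ}, there are a neighborhood $V$ of $C\cap K$ and a function $\psi\ge0$ with $L\psi\ge c>0$ on unit vectors over $\overline V$. Put $g=e^{B\psi}$, where $B$ will be fixed at the end, and consider
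$$g-\log\operatorname{dist}(\cdot,K)\quad\hbox{on }C_i\cap\overline V.$$
As $i\to\infty$, this function stays bounded on $C_i\cap\partial V$, while its maximum tends to infinity. So for large $i$ the maximum is attained at a point $q\in V$, and $\delta=\operatorname{dist}(q,K)$ is as small as we like. Let $p\in K$ be a nearest point to $q$. Parametrize a branch of $C_i$ at $q$ by a holomorphic disc $\alpha(s)$ for which $\xi'=\alpha_x(0)$ is a unit vector. Then
$$\Phi(s,y)=g(\alpha(s))-\log|\alpha(s)-y|,\qquad y\in K,$$
has a local maximum at $(0,p)$.

Let $R=q-p$, and let $n$ be its orthogonal projection to $T_pM$. Write the projection of $\xi'$ to $T_pM$ as
$$\xi+(a+bJ)n,\qquad \xi\perp n,\ Jn.$$
Let $\gamma$ be a holomorphic disc with $\gamma(0)=p$ and $\gamma_x(0)=\xi$, taken constant if $\xi=0$. We claim that
\begin{equation}\label{neg}
\Delta_s\,\Phi(s,\gamma(s))\le0\quad\hbox{at }s=0.
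\end{equation}
This is clear if $\xi=0$. Otherwise choose a smooth map $\sigma$ near $p$ with $\sigma(\gamma(s))=s$, and put $f(y)=\Phi(\sigma(y),y)$. Then $f|_K$ has a local maximum at $p$. Since $\partial_s\Phi(0,p)=0$, we have $df(p)=\langle n,\cdot\rangle/\delta^2$. Lemma \ref{test} gives $Lf(\xi)\le0$, which is \eqref{neg}.

With $\rho=\alpha-\gamma$, inequality \eqref{neg} reads
\begin{equation}\label{lap}
Lg(\xi')\le\frac{|\rho_x|^2+|\rho_y|^2}{\delta^2}-2\,\frac{\langle R,\rho_x\rangle^2+\langle R,\rho_y\rangle^2}{\delta^4}+\frac{\langle R,\Delta\rho\rangle}{\delta^2}.
\end{equation}
In the following estimates, the implied constants do not depend on $i$ or $B$. Put $\kappa=\sqrt{a^2+b^2}$. We have $|n|^2=\delta^2+O(\delta^4)$ and $\kappa|n|\le1$. At $s=0$,
$$\rho_x=(a+bJ)n+O(\delta),\qquad \rho_y=(aJ-b)n+O(\delta),$$
$$\Delta\rho=Q(\xi')-Q(\xi)=O((1+\kappa)\delta).$$
In particular,
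$$\langle R,\rho_x\rangle=a|n|^2+O(\delta^2),\qquad \langle R,\rho_y\rangle=-b|n|^2+O(\delta^2).$$
So the first two terms on the right of \eqref{lap} are $2\kappa^2+O(1+\kappa)$ and $-2\kappa^2+O(1+\kappa)$, and the third is $O(1+\kappa)$.

Since $R$ is orthogonal to $\xi$ and $J\xi$, the equation $\partial_s\Phi(0,p)=0$ says that $\langle R,\rho_x\rangle=\delta^2dg(\xi')$ and $\langle R,\rho_y\rangle=\delta^2dg(J\xi')$. Hence $\kappa=O(1+|\partial g(\xi')|)$. Altogether,
$$Lg(\xi')\le A\,(1+|\partial g(\xi')|)$$
with $A$ independent of $i$ and $B$. On the other hand, by \eqref{chain},
$$Lg-A|\partial g|\ge Be^{B\psi}\big(c+B|\partial\psi|^2-A|\partial\psi|\big)\ge Be^{B\psi}\Big(c-\frac{A^2}{4B}\Big)$$
on unit vectors. For large $B$ this exceeds $A$, a contradiction.
\end{proof}

\section{Deforming curves with positive Chern number}
The goal of this section is Proposition \ref{saddle}. It says that, for generic $J$, a curve with $c_1\ge2$ can be pushed across any hypersurface that it touches.

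\subsection{The normal operator}
We recall the deformation theory of \cite{IS} and \cite[Section 3]{W1}. Let $u:(\Sigma,j)\to(M,J)$ be a nonconstant holomorphic map from a closed connected surface of genus $g$. The image of $du$ lies in a complex line subbundle $T_u\subset u^*TM$. Near a point of multiplicity $k$, in a holomorphic coordinate $z=x+iy$,
$$du(\partial_x)=z^{k-1}e,$$
where $e$ is a smooth nonvanishing section of $T_u$. The point is critical if $k\ge2$. Let $Z=\sum(k-1)$ be the total order of the critical points. The bundle $N=u^*TM/T_u$ has degree $c_1(u)+2g-2-Z$. We write $v^\perp$ for the image in $N$ of a vector $v$.

An {\it infinitesimal deformation} of $u$ is a section $v$ of $u^*TM$ which, together with some variation of $j$, solves the linearized Cauchy--Riemann equation. The linearized operator induces a real linear Cauchy--Riemann operator $D$ on $N$, and $\ker D$ consists exactly of the normal parts of infinitesimal deformations. The map $u$ is {\it regular} if and only if $D$ is onto. In that case every infinitesimal deformation, with its variation of $j$, is the velocity of a smooth path $(j_t,u_t)$ of holomorphic maps.

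By \cite{HLS}, a real linear Cauchy--Riemann operator on a line bundle of degree greater than $2g-2$ is onto. So an immersion with $c_1(u)\ge1$ is regular. If $c_1(u)\ge2$, then in addition the evaluation map $\ker D\to N_z$ is onto for every $z$.

At a critical point $z$, the derivative $\nabla v(z)$ of an infinitesimal deformation is complex linear and does not depend on the connection on $TM$. We say that $v$ {\it unfolds} $z$ if $(\nabla v(z))^\perp\ne0$.

\begin{lemma}\label{generic}
Let $U$ be an open subset of a closed symplectic $4$-manifold, and let $J_0$ be tamed. For $J$ in a Baire subset of the tamed structures equal to $J_0$ outside $U$, every simple curve $u$ meeting $U$ has the following properties.
\begin{enumerate}
\item The map $u$ and all its unbranched covers are regular.
\item Each critical point of $u$ is unfolded by an infinitesimal deformation.
\item The map $u$ is a $C^\infty$ limit of holomorphic immersions.
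\end{enumerate}
\end{lemma}
\begin{proof}
The first property is \cite[Theorem B]{W3}, in the tame version noted there. For the others we use $1$-jet transversality, see \cite[Section 2]{OZ} and \cite[Section 4.6]{W2}. It states that, for generic $J$, the section $(u,z)\mapsto du(z)$ over the moduli space of simple curves with one marked point is transverse to zero. Its proof perturbs $J$ only near the image of an injective point, so it applies to tamed perturbations supported in $U$.

Transversality at $(u,z)$ means that $(v,\zeta)\mapsto\nabla v(z)+\nabla_\zeta du$ is onto $\operatorname{Hom}_{\mathbb C}(T_z\Sigma,T_{u(z)}M)$. The second term takes values in $T_u$, which gives (2). The zero set has codimension $4$, so the non-immersed curves form a set of measure zero in the unmarked moduli space. This gives (3).
\end{proof}

\subsection{The saddle point property}

\begin{prop}\label{saddle}
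Let $u$ be regular, with $c_1(u)\ge2$, and suppose each of its critical points is unfolded by an infinitesimal deformation. Let $z_*\in\Sigma$, and let $h$ be a smooth function near $p=u(z_*)$ with $dh(p)\ne0$. Then there are holomorphic maps $u'$ arbitrarily close to $u$, and points $z'$ arbitrarily close to $z_*$, such that $h(u'(z'))>h(p)$.
\end{prop}
\begin{proof}
Suppose not, so that $h(u'(z'))$ has a local maximum at $(u,z_*)$. Put $\nu=dh(p)$. Then $\nu(v(z_*))=0$ for every infinitesimal deformation $v$.

We will use the following deformations. At a point of multiplicity $k$, take $0\le m\le k-1$, a number $a\in\mathbb C$, and a cutoff function $\chi$ equal to $1$ near the point. Let $\xi$ be the vector field
\begin{equation}\label{xi}
\xi=a\chi z^{-m}\partial_x,
\end{equation}
where complex numbers act through $j$. Then $du(\xi)=a\chi z^{k-1-m}e$ is smooth, and the Lie derivative $\mathcal L_\xi j$ vanishes near the point. This pair solves the linearized equation away from the point, being the derivative of a reparametrization. By continuity it solves it everywhere. Taking $m=k-1$ at $z_*$, we see that $\nu$ vanishes on $T_u$. So $\nu$ is a nonzero functional on $N_{z_*}$.
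\bigskip

\noindent{\bf Step 1: The point $z_*$ is not critical.}

Otherwise, let $v$ unfold $z_*$ and let $u_t$ be a path with velocity $v$. Consider the Hessian of $h(u_t(z))$ at $(0,z_*)$. Its $zz$ block is $\nu(\nabla du)$, which is zero because $\nabla du(z_*)$ takes values in $T_u$. Its mixed block is $\zeta\mapsto\nu(\nabla_\zeta v)$. This is nonzero, since $\zeta\mapsto(\nabla_\zeta v)^\perp$ is onto $N_{z_*}$. Thus the Hessian is indefinite, which is impossible at a maximum.
\bigskip

\noindent{\bf Step 2: A Lagrange multiplier.}

Fix $r>2$. The functional $s\mapsto\nu(s(z_*))$ on $W^{1,r}(N)$ vanishes on the kernel of the surjective operator $D$. So there is a nonzero integrable section $\eta$ of $K_\Sigma\otimes N^*$ such that
\begin{equation}\label{mult}
\nu(s(z_*))=\operatorname{Re}\int_\Sigma\eta\wedge Ds\quad\hbox{for all }s.
\end{equation}
Away from $z_*$, the section $\eta$ solves the adjoint Cauchy--Riemann equation. By the similarity principle it is locally a holomorphic function times a continuous nonvanishing factor, and this also holds on a punctured disc at $z_*$. Being integrable, it has at most a simple pole there. So the number of its zeros away from $z_*$, counted with multiplicity, is at most
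$$\deg(K_\Sigma\otimes N^*)+1=Z-c_1(u)+1<Z.$$
If $Z=0$, this is already a contradiction. Otherwise there is a critical point $z_0\neq z_*$, of multiplicity $k$, at which $\eta$ vanishes to order $m-1$ for some $1\le m\le k-1$. In a coordinate centered at $z_0$ and a complex trivialization of $N$,
$$\eta=\big(\eta_0z^{m-1}+o(|z|^{m-1})\big)\,dz,\qquad \eta_0\ne0.$$
\medskip

\noindent{\bf Step 3: The second variation.}

Let $v$ unfold $z_0$, and let $(j_t,u_t)$ be a path with velocity $v$. Let $\xi$ be as in \eqref{xi}, with this $m$ and with support in a small disc about $z_0$ that misses $z_*$. Its flow $\phi_t$ is defined for small $t$ on each compact subset of $\Sigma\setminus\{z_0\}$. Choose a path $(\tilde\jmath_t,\tilde u_t)$ of holomorphic maps on $\Sigma$ with velocity
$$(\dot\jmath+\mathcal L_\xi j,\ v+du(\xi)).$$

On $\Sigma\setminus\{z_0\}$, the two paths $(\tilde\jmath_t,\tilde u_t)$ and $(\phi_t^*j_t,u_t\circ\phi_t)$ are holomorphic and agree to first order. Let $w$ be the acceleration of $\tilde u_t$ at $t=0$ minus that of $u_t\circ\phi_t$. Differentiating the two Cauchy--Riemann equations twice and subtracting, we find that $w$ solves the linearized equation. Hence $Dw^\perp=0$ on $\Sigma\setminus\{z_0\}$. Since $\phi_t$ fixes $z_*$,
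\begin{equation}\label{second}
\frac{d^2}{dt^2}\Big|_{t=0}h(\tilde u_t(z_*))=\frac{d^2}{dt^2}\Big|_{t=0}h(u_t(z_*))+\nu(w(z_*)).
\end{equation}

We compute the singularity of $w$, using a connection on $TM$ with $\nabla J=0$. The accelerations of $u_t$ and $\tilde u_t$ are bounded near $z_0$. So is $du(\xi)$, and therefore so are the torsion terms. It follows that
$$w=-2\nabla_\xi v-\nabla_\xi(du(\xi))+O(1).$$
Because $v$ unfolds $z_0$, we have $(\nabla_\xi v)^\perp=\beta az^{-m}+O(|z|^{1-m})$ with $\beta\ne0$. Next, write $(\nabla_\zeta e)^\perp=b(z)\zeta+b'(z)\bar\zeta$ with $b,b'$ smooth. Then
$$\big(\nabla_\xi(du(\xi))\big)^\perp=az^{k-1-m}\big(b\,az^{-m}+b'\,\bar a\bar z^{-m}\big).$$
This is $O(|z|^{1-m})$ unless $m=k-1$. In all cases there are constants $b_0,b_0'$, independent of $a$, such that
$$w^\perp=-(2\beta a+b_0a^2)z^{-m}-b_0'|a|^2\bar z^{-m}+O(|z|^{1-m}).$$

Apply \eqref{mult} to $s=\vartheta_\epsilon w^\perp$, where $\vartheta_\epsilon$ is a radial cutoff function which vanishes for $|z|\le\epsilon$ and equals $1$ for $|z|\ge2\epsilon$. Only the derivative of $\vartheta_\epsilon$ contributes to $Ds$. The term $\bar z^{-m}$ drops out on integrating over the angle, and the error terms tend to zero with $\epsilon$. We are left with the residue of the first term:
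$$\nu(w(z_*))=\operatorname{Re}(Aa+Ba^2),$$
where $A$ is a nonzero multiple of $\eta_0\beta$, and $A,B$ do not depend on $a$. This expression is unbounded above on $\mathbb C$. So the left side of \eqref{second} is positive for some $a$, contradicting maximality.
\end{proof}

\section{Curves in the complement of a local maximum set}
We now prove Theorem \ref{meet}. The assumptions on $K$ involve only the germ of $J$ along $K$, so we are free to change $J$ elsewhere and to blow down spheres disjoint from $K$.

We use two standard constructions. An irreducible holomorphic curve can be changed, in an arbitrarily small neighborhood of its singular points, into a connected embedded symplectic surface in the same class \cite{Mc2}. By the adjunction inequality, the result is an exceptional sphere only if the curve was one. Also, two distinct embedded holomorphic curves can be made to meet transversally, positively and $\omega$-orthogonally by a small isotopy of one of them through symplectic surfaces, see \cite{Mc2} and \cite[Lemma 2.3]{Go}.

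For a fixed tamed $J$, curves of bounded area lie in finitely many homology classes, and so have bounded genus. Thus Gromov compactness applies under an area bound alone.

\begin{proof}(of Theorem \ref{meet})
Let $\omega$ tame $J$. Call a connected embedded symplectic surface $S\subset M\setminus K$ {\it good} if $c_1(S)>0$ and $S$ is not an exceptional sphere. Then $S^2=c_1(S)+2g(S)-2\ge0$. By smoothing, it is enough to show that there is no good surface.

Suppose there is one, and choose such an example $(M,\omega,J,K)$ with $b_2(M)$ minimal. After perturbing and rescaling $\omega$, we may assume that $[\omega]$ is integral. Define the {\it weight} of a surface or curve with $c_1>0$ to be its area if $c_1\ge2$, and twice its area if $c_1=1$. Let $S$ be a good surface of least weight, and call this weight $b$. Change $J$ away from $K$ so that $S$ is holomorphic.

Since $K$ contains no closed curve, Gromov compactness gives a closed neighborhood $W$ of $K$ which contains no closed curve of area at most $b$. Perturb $J$ on $M\setminus W$ as in Lemma \ref{generic}. The conclusions of that lemma then hold for all simple curves of area at most $b$. The embedded curve $S$ is regular, so it persists under a small perturbation. We keep the names $J$ and $S$.
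\bigskip

\noindent{\bf Step 1: There is no holomorphic exceptional sphere in $M\setminus K$.}

Suppose $E$ is one. Isotope $S$ to meet $E$ orthogonally in $l\ge0$ points, so that it is a union of fibers in a small standard neighborhood of $E$. Blow down $E$ symplectically \cite{Mc1}. In the resulting ball the fibers extend to $l$ complex lines through the origin. Smoothing this point gives a connected symplectic surface with Chern number $c_1(S)+l>0$ and square $S^2+l^2\ge0$. It is a good surface in the blowdown, and nothing has changed near $K$. This contradicts the minimality of $b_2(M)$.

Consequently, every irreducible curve in $M\setminus K$ with $c_1>0$ smooths to a good surface, and has weight at least $b$.
\bigskip

\noindent{\bf Step 2: The curves of least weight sweep out a compact set.}

Let $\mathcal S$ be the set of irreducible curves in $M\setminus K$ with $c_1>0$ and weight $b$. Let $P$ be their union. We claim:
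\begin{itemize}
\item[$(*)$] If a holomorphic cycle $\sum m_iC_i$ in $M\setminus K$, with integers $m_i>0$, has area $b$ and $c_1\ge2$, then every $C_i$ belongs to $\mathcal S$.
\end{itemize}
Indeed, a component with $c_1\ge2$ has area at least $b$, so it is the whole cycle. If there is no such component, the components with $c_1=1$ have total multiplicity at least $2$. Each has area at least $b/2$, so they all have area $b/2$ and there are no others. In the same way, a cycle in $M\setminus K$ with area $b/2$ and $c_1=1$ is a single member of $\mathcal S$ with multiplicity one.

Take a sequence in $\mathcal S$. By Lemma \ref{generic} (3), we may replace its members by nearby immersed ones without changing the possible limits. A subsequence lies in a fixed class and converges to a holomorphic cycle. By Proposition \ref{cont}, this cycle is disjoint from $K$. By the last paragraph, its components belong to $\mathcal S$. Hence $P$ is compact.

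Let $\Gamma\subset P$ be the union of those members of $\mathcal S$ which have $c_1=1$ and geometric genus zero. These curves are regular of index zero, hence isolated. We have just seen that they cannot bubble. So there are finitely many of them, and $M\setminus\Gamma$ is open and connected.
\bigskip

\noindent{\bf Step 3: A boundary point of $P$.}

The set $P\setminus\Gamma$ is closed in $M\setminus\Gamma$. It is nonempty, because $S\in\mathcal S$ is not one of the curves in $\Gamma$. It is a proper subset, because it misses $K$. So it has a boundary point. In a coordinate ball about this point disjoint from $\Gamma$, choose $y\notin P$ close to the center, and let $p\in P$ be a nearest point to $y$. The function $h(x)=-|x-y|^2$ has $dh(p)\ne0$, and $h|_P$ has a local maximum at $p$.

Let $C\in\mathcal S$ pass through $p$. If $c_1(C)\ge2$, let $u$ be its normalization. If $c_1(C)=1$, the normalization has positive genus, since $p\notin\Gamma$. In this case let $u$ be a connected unbranched double cover of it.

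In both cases $u$ has area $b$ and $c_1(u)\ge2$, and it is regular by Lemma \ref{generic} (1). Its critical points can be unfolded by Lemma \ref{generic} (2); for the cover we pull back the deformations of the simple curve. Every holomorphic map close to $u$ misses $K$, so its image lies in $P$ by $(*)$. Proposition \ref{saddle} now gives points of $P$ arbitrarily close to $p$ at which $h>h(p)$. This contradiction completes the proof.
\end{proof}

\section{Complements of hyperplane sections}
We first prove the positive statement in a form that does not refer to the class of $\omega$.

\begin{theorem}\label{ample}
Let $(M,J)$ be a closed connected tamed almost complex $4$-manifold. Let $C$ be a connected embedded holomorphic curve with $C^2>0$ and $c_1(C)>0$ which meets every closed curve. Then $(M\setminus C,J)$ is Stein.
\end{theorem}
\begin{proof}
We check the two conditions of Proposition \ref{crit} for $X=M\setminus C$. Since $X$ contains no closed curve and $C$ is not an exceptional sphere, the first condition is Theorem \ref{meet}.

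For the second, let $A\subset X$ be compact. If $c_1(C)\ge2$, let $u$ be the inclusion of $C$. If $c_1(C)=1$, then $C^2=2g(C)-1>0$, so $g(C)\ge1$, and we let $u$ be a connected unbranched double cover of $C$. In both cases $u$ is an immersion with $c_1(u)\ge2$. It is therefore regular for the given $J$, and $\ker D\to N_z$ is onto for all $z$. So there is a smooth family of holomorphic immersions $u_s$, with $s$ in a ball and $u_0=u$, such that $(s,z)\mapsto u_s(z)$ is a submersion along $s=0$. Shrink the ball so that all the images miss $A$. Their union contains an open neighborhood $V$ of $C$.

Let $K\subset X$ be compact and have the local maximum property off $A$. The set of $s$ for which the image of $u_s$ misses $K$ is open and contains $0$. No image lies in $K$, since each meets $C$. So this set is also closed, by Proposition \ref{cont}. Hence $K$ lies in the compact set $M\setminus V$.
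\end{proof}

\begin{proof}(of Theorem \ref{main})
Write $[C]=k[\omega]$ with $k>0$. Each connected component $C_0$ of $C$ has $C_0^2=k\,\omega(C_0)>0$.

Suppose $c_1\cdot[\omega]>0$. By \cite{Liu, OO}, $M$ is rational or ruled, so $b^+(M)=1$. Thus $M$ cannot contain two disjoint surfaces of positive square, and $C$ is connected. Every closed curve $C'$ has $C\cdot C'=k\,\omega(C')>0$, and $c_1(C)>0$. So Theorem \ref{ample} applies.

Suppose $c_1\cdot[\omega]\le0$. Then some component $C_0$ has $c_1(C_0)\le0$, and the adjunction formula gives
$$0<C_0^2\le 2g(C_0)-2.$$
By \cite{Wo}, an oriented circle bundle of Euler number $e$ over a surface of genus $g\ge1$ has a smooth foliation transverse to the fibers whenever $|e|\le2g-2$. Choose such a foliation on the unit normal bundle of $C_0$. Scaling by $\epsilon$ and using a tubular neighborhood, we get a foliation $\mathcal F_\epsilon$ of the boundary $Y_\epsilon$ of the $\epsilon$-tube about $C_0$.

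The scaling multiplies the vertical components of tangent vectors by $\epsilon$. So as $\epsilon\to0$, the tangent planes of $\mathcal F_\epsilon$ approach those of $C_0$ uniformly, and the latter are $J$-complex lines. Hence there is an automorphism $\Psi$ of $TM$, equal to the identity outside a thin neighborhood of $Y_\epsilon$ and $C^0$-close to the identity, which carries a field of $J$-complex lines along $Y_\epsilon$ to $T\mathcal F_\epsilon$. For small $\epsilon$, the structure $J'=\Psi J\Psi^{-1}$ is tamed by $\omega$. It equals $J$ near $C$, and the leaves of $\mathcal F_\epsilon$ are $J'$-holomorphic.

Thus $Y_\epsilon$ is Levi-flat. A strictly plurisubharmonic function on $M\setminus C$ would attain its maximum over $Y_\epsilon$ at a point of some leaf, which is impossible.
\end{proof}

\begin{remark}\label{robust}
The failure in the second part can be made stable. By \cite{ET}, the foliation $\mathcal F_\epsilon$ is $C^0$-approximated by contact structures of either sign. On each boundary component of the shell between $Y_\epsilon$ and $Y_{2\epsilon}$, choose one which is negative for the boundary orientation. Construct $J'$ as above so that these plane fields are complex. The boundary of the shell is then strictly pseudoconcave, and it remains so under $C^1$-small perturbations of $J'$. A strictly plurisubharmonic function has no maximum on a compact domain with such a boundary.
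\end{remark}

Both cases of Theorem \ref{main} can occur on the same ruled surface.

\begin{example}
Let $M=S^2\times\Sigma_g$ with $g\ge2$, and give the factors positive integer areas $a$ and $b$. Then $c_1\cdot[\omega]=2b-(2g-2)a$. So the complement of a hyperplane section is Stein for all tamed $J$ making it holomorphic if and only if $b>(g-1)a$. In particular, the condition $b^+=1$ is not sufficient.
\end{example}

\begin{proof}(of Corollary \ref{wein})
After shrinking it by the Liouville flow, we may regard the complementary Liouville domain $(F,\lambda)$ as a subset of $M\setminus C$, with $d\lambda=\omega$. Let $\rho\in[\frac12,1]$ be the radial coordinate on a collar of $\partial F=\{\rho=1\}$. Choose a compatible $J$ for which $C$ is holomorphic and $\lambda=-d\rho\circ J$ on the collar. Then $\rho$ is strictly plurisubharmonic.

Theorem \ref{main} gives a strictly plurisubharmonic function $\psi$ on $F$, and we may normalize it so that $\frac23<\psi<\frac34$. A regularized maximum $\phi$ of $\psi$ and $\rho$ is strictly plurisubharmonic on $F$ and equals $\rho$ near $\partial F$. Perturb it in the interior to be Morse, and put $\lambda_\phi=-d\phi\circ J$.

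The forms $(1-t)\lambda+t\lambda_\phi$ agree near $\partial F$ and their differentials tame $J$, so they form a Liouville homotopy. The Liouville field $X$ of $\lambda_\phi$ vanishes exactly at the critical points of $\phi$, and satisfies
$$d\phi(X)=\lambda_\phi(JX)=d\lambda_\phi(X,JX)\ge c|X|^2$$
for some $c>0$. Hence $(F,\lambda_\phi,\phi)$ is a Weinstein domain.
\end{proof}

Theorem \ref{meet} allows arbitrary singularities, but the proof of Theorem \ref{ample} uses that $C$ is immersed in order to fill a neighborhood of it by curves for a non-generic $J$. We do not prove the existence of an exhaustion when $C$ has cusps.

\begin{thebibliography}{99}
\bibitem{Be} G. Beiner, {\it The ECH and alternative ECH capacities of closed symplectic 4-manifolds}, arXiv:2608.19042.
\bibitem{DS} K. Diederich and A. Sukhov, {\it Plurisubharmonic exhaustion functions and almost complex Stein structures}, Michigan Math. J. 56 (2008); arXiv:math/0603417.
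\bibitem{Do} S. K. Donaldson, {\it Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).
\bibitem{EG} Y. Eliashberg and M. Gromov, {\it Convex symplectic manifolds}, Proc. Sympos. Pure Math. 52, Part 2 (1991).
\bibitem{ET} Y. Eliashberg and W. Thurston, {\it Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.
\bibitem{Gi} E. Giroux, {\it Remarks on Donaldson's symplectic submanifolds}, Pure Appl. Math. Q. 13 (2017); arXiv:1803.05929.
\bibitem{Go} R. Gompf, {\it A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
\bibitem{HL} F. R. Harvey and H. B. Lawson, {\it Duality of positive currents and plurisubharmonic functions in calibrated geometry}, Amer. J. Math. 131 (2009).
\bibitem{HLS} H. Hofer, V. Lizan and J.-C. Sikorav, {\it On genericity for holomorphic curves in four-dimensional almost-complex manifolds}, J. Geom. Anal. 7 (1997).
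\bibitem{IS} S. Ivashkovich and V. Shevchishin, {\it Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls}, Invent. Math. 136 (1999).
\bibitem{Liu} A.-K. Liu, {\it Some new applications of general wall crossing formula, Gompf's conjecture and its applications}, Math. Res. Lett. 3 (1996).
\bibitem{Mc1} D. McDuff, {\it The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).
\bibitem{Mc2} D. McDuff, {\it The local behaviour of holomorphic curves in almost complex 4-manifolds}, J. Differential Geom. 34 (1991).
\bibitem{Mc3} D. McDuff, {\it Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).
\bibitem{OZ} Y.-G. Oh and K. Zhu, {\it Embedding property of $J$-holomorphic curves in Calabi--Yau manifolds for generic $J$}, Asian J. Math. 13 (2009); arXiv:0805.3581.
\bibitem{OO} H. Ohta and K. Ono, {\it Notes on symplectic 4-manifolds with $b_2^+=1$, II}, Internat. J. Math. 7 (1996).
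\bibitem{Ro} J.-P. Rosay, {\it Pluri-polarity in almost complex structures}, Math. Z. 265 (2010); arXiv:0902.4452.
\bibitem{Sh} V. Shevchishin, {\it Pseudoholomorphic curves and the symplectic isotopy problem}, arXiv:math/0010262.
\bibitem{Sl} Z. S{\l}odkowski, {\it Local maximum property and $q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. 115 (1986).
\bibitem{Su} D. Sullivan, {\it Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).
\bibitem{W1} C. Wendl, {\it Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. 85 (2010).
\bibitem{W2} C. Wendl, {\it Lectures on holomorphic curves in symplectic and contact geometry}, arXiv:1011.1690.
\bibitem{W3} C. Wendl, {\it Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. 197 (2023); arXiv:1609.09867.
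\bibitem{Wo} J. Wood, {\it Bundles with totally disconnected structure group}, Comment. Math. Helv. 46 (1971).
\end{thebibliography}

\end{document}
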